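\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\renewcommand{\Re}{\operatorname{Re}}

\title{Multiplicative chaos from thick points of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set of points in a random bounded interval of the critical line at which $\log|\zeta|$ exceeds a given level. We determine its measure up to a tight factor, for every level from a small multiple of $\log\log T$ up to any diverging distance below the maximum. Every limit of the normalized measure is equivalent to the multiplicative chaos of the random Euler product, subcritical or critical according to the level. The results are unconditional. They establish the order of magnitude that Fyodorov and Keating conjectured for the volume of thick points of the zeta function.
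\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $\tau$ be uniformly distributed on $[T,2T]$, and put
\[
n=\log\log T,\qquad X(h)=\log|\zeta(\tfrac12+i\tau+ih)|,\qquad h\in\R .
\]
For large $T$, the process $X$ resembles a Gaussian field with variance $n/2$ and covariance $\frac12\log|h-h'|^{-1}$ at short distances. The \emph{thick points} of such a log-correlated field are the points where it exceeds a given fraction of its maximum. Their distribution in space is expected to be governed by multiplicative chaos. This is known, for instance, for the discrete free field \cite{BL} and for a random model of the zeta function \cite{AHK}.

Junnila, Lambert and Webb \cite{JLW} proved it for all fields whose complex exponential moments have suitable asymptotics. They deduced a conjecture of Fyodorov and Keating on the characteristic polynomial of a random unitary matrix. That conjecture was put forward as a model for the following one, which we quote from \cite[Section 2]{FK} without its prediction for the shape of the limit law.

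\begin{conjecture}[Fyodorov and Keating]\label{con:FK}
For $0<\gamma<1$, the random variable
\[
\frac{\frac1{2\pi}\,|\{h\in[0,2\pi]:X(h)>\gamma n\}|}
{\mathfrak a(\gamma)\,\frac{e^{-\gamma^2n}}{\sqrt{\pi n}}\,\frac{G(1+\gamma)^2}{2\gamma G(1+2\gamma)}\,\frac1{\Gamma(1-\gamma^2)}}
\]
has a limit law on $(0,\infty)$. Here $G$ is the Barnes function and $\mathfrak a(\gamma)$ is the arithmetic factor in the moment conjecture for $\zeta$.
\end{conjecture}

The factor $1/\Gamma(1-\gamma^2)$ is the ratio of the typical volume to the mean volume. Its zero at $\gamma=1$ is one source of the prediction \cite{FHK,FK} that the maximum of $X$ on a bounded interval is $m_T+O(1)$, where
\[
m_T=n-\tfrac34\log n .
\]
The leading order of the maximum was found in \cite{Naj,ABBRS}, and tightness around $m_T$ was proved by Arguin, Bourgade and Radziwi\l\l\ \cite{ABR1,ABR2}. For random unitary matrices the limit law of the maximum is now known \cite{PZ,LNPZ}.

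Less is known about the thick points of $\zeta$ itself. The method of \cite{JLW} is not available, since no asymptotic formula for $\E e^{2\gamma X(0)}$ is known for any fixed $0<\gamma<1$. The exponents of the moments over short intervals were found in \cite{AOR}, and Harper \cite{Har2} gave upper bounds near the critical level. For $V\sim\gamma n$, the \emph{mean} volume of $\{X>V\}$ has order $n^{-1/2}e^{-V^2/n}$, by the upper bound of Arguin and Bailey \cite{AB} and the lower bound of Arguin and Creighton \cite{AC}. To our knowledge, the order of the volume in a \emph{typical} interval has not been determined at any such level, and the level sets of $\zeta$ have not been connected to multiplicative chaos. We do both, in a range of levels that extends up to the maximum.

\subsection{Main results}
Let $\theta=(\theta_p)_p$ be a sequence of unimodular numbers indexed by the primes. Under $\P$ we take $\theta_p=p^{-i\tau}$, and under $\Q$ the $\theta_p$ are independent and uniform. Put
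\[
S_r(h)=-\sum_{\log p\le e^r}\log|1-\theta_pp^{-1/2-ih}|,\qquad Z_r=\Q[e^{2S_r(h)}]=\prod_{\log p\le e^r}(1-1/p)^{-1},
\]
and
\[
\mu_{\gamma,r}(dh)=\frac{e^{2\gamma S_r(h)}}{\Q[e^{2\gamma S_r(h)}]}\,dh\quad(0<\gamma<1),\qquad
\mu_{1,r}(dh)=(\log Z_r-S_r(h))\frac{e^{2S_r(h)}}{Z_r}\,dh .
\]
As $r\to\infty$, these converge under $\Q$ to nonnegative measures $\mu_\gamma=\mu_\gamma[\theta]$; see Lemma~\ref{lem:small}. The multiplicative chaos of the Euler product was introduced by Saksman and Webb \cite{SW}. At the critical value $\gamma=1$ we use the derivative normalization of \cite{DRSV}.

For a level $V<m_T$, define
\[
\Lambda=\Lambda_T(V)=\frac{m_T-V}{n^{3/2}}\,e^{-V^2/n},\qquad
\nu_T(dh)=\frac{\1\{X(h)>V\}}{\Lambda}\,dh .
\]

\begin{theorem}\label{thm:main}
Let $T\to\infty$ along any sequence, and let $V=V_T$ satisfy
\[
V/n\to\gamma\in(0,1],\qquad m_T-V\to\infty .
\]
Then the pairs $(\theta,\nu_T)$ are tight for the product and vague topologies. If $(\theta,\nu)$ is any limit in distribution, then almost surely $\nu$ and $\mu_\gamma[\theta]$ are mutually absolutely continuous, and both give positive mass to every nonempty open interval.
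\end{theorem}

Since the sequence of levels is arbitrary, an argument by contradiction and subsequences gives a uniform statement.

\begin{corollary}\label{cor:main}
Let $J$ be a bounded interval of positive length and let $\varepsilon>0$. There is a constant $C$ such that, for all $T\ge C$ and all $\varepsilon n\le V\le m_T-C$,
\[
\P\big(C^{-1}\Lambda_T(V)\le|\{h\in J:X(h)>V\}|\le C\Lambda_T(V)\big)\ge1-\varepsilon .
\]
In particular, the random variables in Conjecture~\ref{con:FK} are tight in $(0,\infty)$.
\end{corollary}

With $\gamma=V/n$, the denominator in Conjecture~\ref{con:FK} has order $(n-V)n^{-3/2}e^{-V^2/n}$. So the prediction, including the zero of $1/\Gamma(1-\gamma^2)$, has the correct order as $\gamma\to1$ for as long as $m_T-V$ is at least of order $\log n$. Beyond that point, $n-V$ must be replaced by $m_T-V$. For large $y=O(\sqrt n)$, the points above $m_T-y$ have measure of order $ye^{2y}/\log T$. The same growth law holds for branching Brownian motion \cite{CHL}. At the top of its range, Corollary~\ref{cor:main} recovers the lower bound $m_T-O(1)$ for the maximum, which is the main conclusion of \cite{ABR2}.

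We do not prove that the limit $\nu$ is unique, or that $d\nu/d\mu_\gamma$ is constant, so the convergence in Conjecture~\ref{con:FK} remains open. The density reflects the behavior of $\zeta$ on the scale of the spacing of its zeros, which we control only through inequalities.

The proof compares $X$ with a family of random walks and uses barriers and second moments, as in \cite{Bra,Ber,JLW}. The upper bound applies the twisted fourth moment scale by scale, following \cite{ABR1,AB}. It separates points by their first large increment, following \cite{Har1}. The lower bound uses that $\zeta$ divided by a finite Euler product has no small nonzero frequencies, as does \cite{ABR2}. It also uses the subharmonicity of $(\log|\zeta|-V)_+$, which appears in a related role in \cite{SCLT}.

Two devices let us treat all levels at once. First, we add a small Gaussian noise to the prime sums. Their joint law then has a density, which we compare with a Brownian one in \emph{relative} error (Proposition~\ref{prop:comp}). Second, a deterministic lemma converts thick points of the Euler product into a lower bound for the \emph{measure} of thick points of $\zeta$, with no information about zeros (Lemma~\ref{lem:det}).

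\subsection{Notation and conventions}
We work along the sequence in Theorem~\ref{thm:main} and write
\[
y=m_T-V,\qquad \gamma_T=V/n,\qquad \kappa=m_T/n .
\]
We fix a compact interval $I$ with distinct integer endpoints. There are two integer parameters, $\ell$ and $r$. In all estimates $\ell$ is large, $r$ is large in terms of $\ell$, and $T$ is large in terms of everything else. Constants $c,C$, and those implied by $O$, $\lesssim$ and $\asymp$, depend only on $\gamma$ and $I$ unless a subscript says otherwise. The symbol $o(1)$ refers to $T\to\infty$. Brownian motions and bridges have variance $1/2$ per unit time. We put $\cP_k=\{p:e^{k-1}<\log p\le e^k\}$.

\subsection{Organization of the paper}
Section~\ref{sec:steps} states the intermediate results and deduces Theorem~\ref{thm:main}. Section~\ref{sec:proofs} proves them from the comparison with Brownian motion, which is verified in Section~\ref{sec:zeta}. The appendices contain a barrier estimate and the construction of $\mu_\gamma$.

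\section{Main steps of the proof of Theorem~\ref{thm:main}}\label{sec:steps}

\subsection{Notation}
Let $N=\lfloor n\rfloor-\ell$ and $q_t=\min(t,n-t)$, so that $q_t\ge\ell$ on $[r,N]$. For $r<k\le N$, the \emph{cells of level $k$} are the dyadic subintervals of $I$ whose length lies in $(\frac12e^{-k}q_k^{-5},e^{-k}q_k^{-5}]$. These partitions are nested. Let $h_k$ be the center of the cell of level $k$ containing $h$.

\subsubsection*{The small primes}
For $\beta\in(0,1]$ and a function $\sigma$ on $I$, put $x=r-\sigma$ and
\[
D_\beta=\min\Big(x,\frac1{1-\beta}\Big)\1\{x\ge r^{1/5}\}\,e^{2\beta\sigma-\beta^2r},\qquad
D'_\beta=r^{1/5}\1\{x<r^{1/5}\}\,e^{2\beta\sigma-\beta^2r},
\]
with $1/0=\infty$. We use the same letters for the measures with these densities, and write $D=D_\gamma$ and $D'=D'_\gamma$. The next lemma is proved in Appendix~\ref{app:chaos}.

\begin{lemma}\label{lem:small}
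Let $\beta\in(0,1]$. Under $\Q$ there is a random Radon measure $\mu_\beta\ge0$ such that, for every bounded interval $J$, we have $\mu_{\beta,r}(J)\to\mu_\beta(J)$ in probability and $\Q(\mu_\beta(J)>0)\in\{0,1\}$.

Fix $J\subset I$ and $\eta>0$. With $\Q$-probability tending to one as $r\to\infty$,
\begin{equation}\label{eq:small}
\max_IS_r\le r+2\log r,\qquad \max_I|S_r'|\le re^r,
\end{equation}
and every $\sigma$ with $|\sigma-S_r|\le1$ on $I$ satisfies
\begin{equation}\label{eq:Dmu}
D_\beta'(I)\le r^{-1/20},\qquad C_\beta^{-1}\mu_\beta(J)-\eta\le D_\beta(J)\le C_\beta\mu_\beta(J)+\eta .
\end{equation}
\end{lemma}

Partition the torus of the coordinates $\theta_p$ with $\log p\le e^r$ into finitely many boxes, on each of which $S_r(h)$ varies by at most $1/2$ for every $h\in I$. Suppose that a box $B$ contains a point satisfying \eqref{eq:small}. Fix one such point, and let $\sigma(h)$ be the value of $S_r(h_{r+1})$ there. Then $\sigma$ is constant on cells of level $r+1$, and $|\sigma-S_r|\le1$ on $I$ for all $\theta\in B$. We call such a box \emph{good} if
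\[
D_\beta(I)\le\sqrt\ell\quad\text{and}\quad D'_\beta(I)\le r^{-1/20}\qquad\text{for }\beta\in\{\gamma,1\}.
\]
By Lemma~\ref{lem:small}, the good boxes have total $\Q$-measure at least $1-\varepsilon(\ell)$, where $\varepsilon(\ell)\to0$. From now on $B$ is a good box, and $\P_B$ is $\P$ conditioned on $\theta\in B$. The Kronecker--Weyl theorem gives $\P(\theta\in B)\to\Q(B)$.

\subsubsection*{The walks}
Enlarge the probability space by attaching to each cell of each level a standard Gaussian variable and a Brownian bridge of duration one, all independent of each other and of $\tau$. Let $G_k(h)$ be the Gaussian variable of the cell of level $k$ containing $h$, and put
\[
Y_k(h)=\Re\sum_{p\in\cP_k}\theta_pp^{-1/2-ih},\qquad U_k(h)=Y_k(h_k)+q_k^{-5}G_k(h).
\]
The path $W_h:[r,N]\to\R$ starts at $\sigma(h)$ and has increments $W_h(k)-W_h(k-1)=U_k(h)$. On $[k-1,k]$ it is the linear interpolation plus the bridge of the corresponding cell. Thus $W_h$ on $[r,k]$ depends on $h$ only through its cell of level $k$. A path is \emph{$k$-tame} if $|W(j)-W(j-1)|\le q_j$ for all integers $r<j\le k$.

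Let $\bP_h$ and $\bE_h$ refer to a Brownian motion started at $\sigma(h)$ at time $r$. Put $d_j=e^{-j}q_j^5$, which decreases in $j$.

\begin{proposition}\label{prop:comp}
Let $h\in I$ and $r\le k\le N$. Let $F\ge0$ be a measurable function of a path on $[r,k]$ that vanishes unless the path is $k$-tame.
\begin{enumerate}
\item $\E_B[F(W_h)]=(1+O(1/\ell))\,\bE_h[F]$.
\item $\E_B[F(W_h)e^{4(X(h)-W_h(k))}]\lesssim e^{4(n-k)}\bE_h[F]$.
\item Let $k<N$ and $q=q_{k+1}$. If $\1\{|U_{k+1}(h)|>q\}$ is inserted on the left of \textup{(1)} or \textup{(2)}, the upper bound gains a factor $(C/q)^q$.
\item If $k=N$, then for every $u\in\R$,
\[
\E_B\big[F(W_h)\,|W_h(N)-S_N(h+u)|\big]\lesssim\big(\log^4(2+|u|\log T)+C_r\min(1,|u|)\big)\bE_h[F].
\]
\item Let $k=N$, let $h'\in I$, and let $F'$ be another such function. If $|h-h'|\ge d_{r+1}$, then
\[
\E_B[F(W_h)F'(W_{h'})]\le(1+O(1/\ell))\,\bE_h[F]\,\bE_{h'}[F'].
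\]
If $|h-h'|\ge d_{j+1}$ with $r<j<N$, the left side is $\lesssim\bE_h[F]\sup_\omega\bE_{h'}[F'\mid W=\omega\text{ on }[r,j]]$.
\end{enumerate}
\end{proposition}

\subsection{Step 1, Truncation}
Let $\lambda(t)=r+\kappa(t-r)$. Let $\cA_k$ be the set of $k$-tame paths with
\[
W(t)\le\lambda(t)+20\log q_t\qquad(r\le t\le k).
\]
Let $\cE$ be the event that, for every $h\in I$, the path $W_h$ is $\lfloor n/2\rfloor$-tame and lies in $\cA_k$ for each $k\le N$ for which it is $k$-tame.

\begin{proposition}\label{prop:trunc}
We have $\P_B(\cE)\ge1-O(1/\ell)$.
\end{proposition}

\subsection{Step 2, Thick points of the walks}
Put $\bar q_t=\min(t,n-t+y)$. Let $\cB$ be the set of $N$-tame paths with $W(r)\le r-r^{1/5}$ and
\[
W(t)\le\lambda(t)-\tfrac7\gamma\log\bar q_t\qquad(r\le t\le N).
\]
With $a=\ell^6$, $K^+=[-a,a]$ and $K^-=[a,a+1]$, define on $I$
\[
\rho^\pm(dh)=\Lambda^{-1}\1\{W_h\in\cB,\ W_h(N)-V\in K^\pm\}\,dh .
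\]

\begin{proposition}\label{prop:mom}
For $\rho=\rho^\pm$ and every interval $J\subset I$,
\[
\E_B\rho(J)\asymp_\ell D(J),\qquad
\E_B[\rho(J)^2]\le(1+C/\ell)(\E_B\rho(J))^2+C_\ell r^{-1}\E_B\rho(J).
\]
\end{proposition}

\subsection{Step 3, From the walks to the zeta function}
Let $\Phi=\1\{X>V\}(1+(X-V)^2)$.

\begin{proposition}\label{prop:up}
We have $\E_B[\1_\cE\int_I\Phi]\lesssim_\ell\Lambda$. There is a random measure $\epsilon\ge0$ with $\E_B\epsilon(I)\lesssim\ell^{-1/2}$ such that $\nu_T\le\rho^++\epsilon$ on $I$ whenever $\cE$ holds.
\end{proposition}

\begin{proposition}\label{prop:low}
There is a random measure $0\le\rho^\circ\le\rho^-$ with $\E_B\rho^\circ\ge(1-1/\ell)\E_B\rho^-$ and the following property. If $J'$ is a compact interval in the interior of an interval $J\subset I$, then for every $b>0$,
\begin{equation}\label{eq:low}
\rho^\circ(J')\le b\,\nu_T(J)+\frac1{b\Lambda}\int_J\Phi+o(1),
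\end{equation}
where the error tends to zero in probability.
\end{proposition}

\subsection{Conclusion}
Let $\cJ$ be a finite partition of $I$ into intervals, and take $r$ large in terms of $\ell$ and $\cJ$. By Proposition~\ref{prop:mom}, for $J\in\cJ$ and $L>0$,
\[
\E_B(\rho^+(J)-LD(J))_+\le\frac{\E_B[\rho^+(J)^2]}{LD(J)}\le\frac{C_\ell}L\Big(D(J)+\frac1r\Big).
\]
If $D(J)=0$, the left side is zero.

For the other direction, choose $J'$ as in Proposition~\ref{prop:low} with $D(J')\ge D(J)/2$, and put $m=\E_B\rho^-(J')\ge c_\ell D(J)$. Propositions~\ref{prop:mom} and~\ref{prop:low} give
\[
\E_B[(\rho^\circ(J')-m)^2]\le Cm^2/\ell+C_\ell m/r.
\]
By Chebyshev's inequality,
\[
\E_B\big(D(J)-2c_\ell^{-1}\rho^\circ(J')\big)_+\le D(J)\,\P_B(\rho^\circ(J')<m/2)\le CD(J)/\ell+C_\ell/r .
\]

Now sum over $J$, and use Proposition~\ref{prop:up}, the bound $D(I)\le\sqrt\ell$, and \eqref{eq:low} with $b$ large in terms of $\ell$. By Markov's inequality and Proposition~\ref{prop:trunc}, there is $L=L(\ell)$, \emph{independent of $\cJ$}, such that
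\begin{equation}\label{eq:sandwich}
\P_B\Big(\sum_{J\in\cJ}\big[(\nu_T(J)-LD(J))_++(D(J)-L\nu_T(J))_+\big]>\ell^{-1/4}\Big)\lesssim\ell^{-1/4}.
\end{equation}

\emph{Tightness.} Since $\ell$ is arbitrary, Propositions~\ref{prop:trunc} and~\ref{prop:up} show that $\Lambda^{-1}\int_I\Phi$ is tight under $\P$. It dominates $\nu_T(I)$, and $I$ is arbitrary.

\emph{Equivalence.} Let $(\theta,\nu)$ be a limit, so that $\theta$ has law $\Q$. The law of $\nu$ is translation invariant, so $\nu$ has no fixed atoms. The boundaries of the boxes are null. Hence \eqref{eq:sandwich} passes to the limit. Sum over the good boxes and apply \eqref{eq:Dmu} with $\eta$ small in terms of $\ell$ and $\cJ$. With $L'=CL$, we obtain
\[
\sum_{J\in\cJ}\big[(\nu(J)-L'\mu_\gamma(J))_++(\mu_\gamma(J)-L'\nu(J))_+\big]\le C\ell^{-1/4}
\]
outside an event of probability at most $\varepsilon(\ell)+C\ell^{-1/4}$. This statement no longer involves $r$. Along dyadic partitions, its left side increases to $(\nu-L'\mu_\gamma)^+(I)+(\mu_\gamma-L'\nu)^+(I)$. This dominates the mass in $I$ of the part of either measure that is singular with respect to the other. Letting $\ell\to\infty$ shows that both singular parts vanish.

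\emph{Positivity.} Let $J\subset I$ be an open interval with center $h_0$. We have $S_r(h_0)\le r/2$ with $\Q$-probability tending to one. So we can fix $\ell$, $r$, a good box and $J'$ with $D(J')>0$. Then $\rho^\circ(J')$ has mean bounded below and second moment bounded above as $T\to\infty$. By the Paley--Zygmund inequality, it exceeds a positive constant with probability bounded below. Since $\Lambda^{-1}\int_I\Phi$ is tight, \eqref{eq:low} with $b$ large gives the same conclusion for $\nu_T(J)$.

Thus $\nu(J)>0$, and hence $\mu_\gamma(J)>0$, with positive probability. By Lemma~\ref{lem:small}, $\mu_\gamma(J)>0$ almost surely, and then $\nu(J)>0$ almost surely. This proves Theorem~\ref{thm:main}. \qed

\section{Proofs of Propositions~\ref{prop:trunc}--\ref{prop:low}}\label{sec:proofs}

\subsection{Brownian estimates}
For $1\le u\le n$ we have
\begin{equation}\label{eq:kappa}
e^{\kappa^2u}\asymp e^un^{-3u/(2n)},\qquad n^{u/n}\lesssim u .
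\end{equation}
Since $V^2/n\le\kappa^2n-\kappa y$, it follows that $\Lambda e^n\gtrsim ye^{\kappa y}\to\infty$. For every real $\beta$, the density of a Brownian increment over time $m$ satisfies
\begin{equation}\label{eq:tilt}
(\pi m)^{-1/2}e^{-w^2/m}=(\pi m)^{-1/2}e^{-2\beta w+\beta^2m-(w-\beta m)^2/m}\le m^{-1/2}e^{-2\beta w+\beta^2m}.
\end{equation}

Call $\lambda(t)-W(t)$ the \emph{depth} of the path. It starts at $x=x(h)$, and we put $\bar x=\max(x,r^{1/5})$. Given that the depth at time $k>r$ is $z$, the depth process is a Brownian bridge from $x$ to $z$. If $\bar z\ge\max(z,q_k)$, then $q_t\le\min(\bar x+t-r,\bar z+k-t)^5$ on $[r,k]$. By monotonicity in the endpoints and Lemma~\ref{lem:ballot},
\begin{equation}\label{eq:weak}
\bP_h(\cA_k\mid\lambda(k)-W(k)=z)\lesssim\min\Big(1,\frac{\bar x\bar z}{k-r}\Big).
\end{equation}

Let $n/2-1\le k\le N$ and $W(k)=V+v$. Use \eqref{eq:weak} with $\bar z=y+|v|+n-k$, and \eqref{eq:tilt} with $\beta=\gamma_T$. The exponent on the right of \eqref{eq:tilt} is
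\[
-V^2/n-\gamma_T^2(n-k)-2\gamma_Tv+2\gamma_T\sigma(h)-\gamma_T^2r.
\]
Since $n/y\to1/(1-\gamma)$, we obtain
\begin{equation}\label{eq:one}
\bP_h(\cA_k,\ W(k)-V\in dv)\lesssim\Lambda\,(D+D')(h)\,(n-k+|v|)\,e^{-2\gamma_Tv}\,dv .
\end{equation}

Now let $k=N$, $|v|\le a+1$ and $x\ge r^{1/5}$. The final depth is $z=y+O(a)$, and the term dropped from the exponent in \eqref{eq:tilt} is $o(1)$. The bridge stays positive with probability $1-e^{-4xz/(N-r)}\asymp\min(1,xy/n)$. Therefore
\begin{equation}\label{eq:straight}
\bP_h(W\le\lambda\text{ on }[r,N],\ W(N)-V\in dv)\asymp_\ell\Lambda D(h)\,dv .
\end{equation}
We have $q_t\le\bar q_t\le\min(x+t-r,z+N-t)^5$. By Lemma~\ref{lem:ballot}, replacing $\lambda$ in \eqref{eq:straight} by the barrier of $\cA_N$ or of $\cB$ changes the left side by a factor $1+O(r^{-1/20})$.

On the event in \eqref{eq:straight}, the depth is the modulus of a three-dimensional Brownian bridge with bounded drift; see Appendix~\ref{app:ballot}. So the conditional probability that the path is not $N$-tame is $\lesssim\sum_je^{-cq_j^2}\lesssim1/\ell$. Using \eqref{eq:one} when $x<r^{1/5}$, we conclude that for all $h\in I$,
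\begin{align}
\bP_h(\cB,\ W(N)-V\in K^\pm)&\asymp_\ell\Lambda D(h),\label{eq:first}\\
\bP_h(\cA_N\setminus\cB,\ W(N)-V\in K^+)&\lesssim_\ell\Lambda\big(r^{-1/20}D(h)+D'(h)\big).\label{eq:repulsion}
\end{align}

\subsection{Proof of Proposition~\ref{prop:trunc}}
There are $O(e^kq_k^5)$ cells of level $k$. By Proposition~\ref{prop:comp}(3), the probability that some path is not $\lfloor n/2\rfloor$-tame is $\lesssim\sum_{k>r}e^kk^5(C/k)^k\lesssim1/\ell$.

All paths start below the barrier, by \eqref{eq:small}. We claim that, for $r\le k<N$, the $\bP_h$-probability of first crossing it during $(k,k+1]$ is
\begin{equation}\label{eq:cross}
\lesssim e^{-(k-r)}\,\bar xe^{-2x}\,q_k^{-38}.
\end{equation}
The barrier is increasing. Hence a path at distance $u\ge0$ below it at time $k$ crosses in the next unit of time with probability $\lesssim e^{-cu^2}$. For $k=r$ we have $u=x+20\log r$, and \eqref{eq:cross} follows. For $k>r$ the depth is $z=u-20\log q_k$. By \eqref{eq:tilt} with $\beta=\kappa$ and \eqref{eq:weak} with $\bar z=u+q_k$, the probability is
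\[
\lesssim(k-r)^{-3/2}e^{-\kappa^2(k-r)}\,\bar xe^{-2\kappa x}\,q_k^{-40\kappa}\int_0^\infty(u+q_k)e^{2u-cu^2}du .
\]
Now \eqref{eq:kappa} and $\kappa\to1$ give \eqref{eq:cross}.

Apply Proposition~\ref{prop:comp}(1) to the $(k+1)$-tame paths with such a crossing, and sum over the cells of level $k+1$. The result is
\[
\lesssim q_k^{-33}\int_I\bar xe^{2\sigma-r}=q_k^{-33}(D_1+D_1')(I)\lesssim q_k^{-33}\sqrt\ell .
\]
Summing over $k$ completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:mom}}
The first moment follows from \eqref{eq:first} and Proposition~\ref{prop:comp}(1). By parts (1) and (5) of that proposition, the pairs with $|h-h'|\ge d_{r+1}$ contribute at most $(1+C/\ell)(\E_B\rho(J))^2$ to the second moment. The pairs with $|h-h'|<d_N$ contribute at most $2d_N\Lambda^{-1}\E_B\rho(J)$, and $d_N/\Lambda\to0$.

It remains to treat $d_{k+1}\le|h-h'|<d_k$ with $r<k<N$. A path in $\cB$ has depth $\xi\ge\frac7\gamma\log\bar q_k$ at time $k$. Consider the probability that a Brownian path from this depth stays below $\lambda$ and ends in $V+K^\pm$. Use \eqref{eq:tilt} with $\beta=\gamma_T$, the inequality $2\gamma_T\kappa-\gamma_T^2\le\kappa^2$, and then \eqref{eq:kappa}. The probability is
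\[
\lesssim_\ell\frac{\xi y}{(N-k)^{3/2}}\,e^{-V^2/n+\kappa^2k-2\gamma_T\xi}
\lesssim\Lambda e^k\Big(\frac{n^{(n-k)/n}}{N-k}\Big)^{3/2}e^{-\gamma\xi}
\lesssim_\ell\Lambda e^k\bar q_k^{-7}.
\]
By Proposition~\ref{prop:comp}(5), these pairs together contribute at most
\[
C_\ell\,\E_B\rho(J)\sum_kd_ke^k\bar q_k^{-7}\le C_\ell\,\E_B\rho(J)\sum_k\bar q_k^{-2}\lesssim_\ell\Big(\frac1r+\frac1y\Big)\E_B\rho(J).
\]
Since $y\to\infty$, the proof is complete. \qed

\subsection{Proof of Proposition~\ref{prop:up}}
For every real $v$,
\[
\Phi\lesssim(1+v^2)\1\{v\ge0\}+e^{4\min(v,0)}e^{4(X-V-v)} .
\]
Take $v=W_h(k)-V$. Parts (1) and (2) of Proposition~\ref{prop:comp} and \eqref{eq:one} give, for $\lfloor n/2\rfloor\le k\le N$,
\begin{equation}\label{eq:Phi}
\E_B[\Phi(h);\ W_h\in\cA_k,\ W_h(k)-V\in dv]\lesssim\Lambda\,(D+D')(h)\,e^{5(n-k)}e^{-\gamma|v|}\,dv .
\end{equation}

On $\cE$, each $h\in I$ falls into one of two cases. Either $W_h\in\cA_N$, or there is $\lfloor n/2\rfloor\le k<N$ with $W_h\in\cA_k$ and $|U_{k+1}(h)|>q_{k+1}=n-k-1$. Part (3) of Proposition~\ref{prop:comp} improves \eqref{eq:Phi} in the second case. The total contribution of that case to the mean of $\Lambda^{-1}\int_I\Phi$ is
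\[
\lesssim\sqrt\ell\sum_ke^{5q_{k+1}}(C/q_{k+1})^{q_{k+1}}\lesssim\ell^{-1/2}.
\]
The first case contributes $\lesssim e^{5\ell}\sqrt\ell$. This proves the first assertion.

The part of the first case with $|W_h(N)-V|>a$ contributes $\lesssim e^{5\ell-\gamma a}\sqrt\ell\lesssim\ell^{-1/2}$. Let $\epsilon$ be the restriction of $\nu_T$ to this part and to the second case, plus
\[
\Lambda^{-1}\1\{W_h\in\cA_N\setminus\cB,\ W_h(N)-V\in K^+\}\,dh.
\]
By \eqref{eq:repulsion} and Proposition~\ref{prop:comp}(1), the last measure has mean mass $\lesssim_\ell r^{-1/20}$. So $\epsilon$ has the required properties. \qed

\subsection{Proof of Proposition~\ref{prop:low}}
Let $\delta=(a+1)e^{-N}$, and write
\[
\Pi_h[f]=\frac1\pi\int_\R\frac{\delta f(h+u)}{\delta^2+u^2}\,du .
\]

\begin{lemma}\label{lem:det}
For every $\tau\in[T,2T]$ and $h\in I$, if $\Pi_h[(V+a-S_N)_+]\le a-3$, then $\Pi_h[(X-V)_+]\ge1$.
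\end{lemma}

\begin{proof}
Let $s_0=\frac12+\delta+i\tau+ih$. If $f$ is analytic and of polynomial growth on $\Re s\ge\frac12$, then $\log|f(s_0)|$ is at most the Poisson integral of $\log|f|$ over the critical line. The factor $1-1/s$ has modulus one on that line, and modulus $1+o(1)$ at $s_0$.

Suppose that $\Pi_h[(X-V)_+]<1$. Taking $f(s)=(1-1/s)\zeta(s)$ gives
\begin{equation}\label{eq:contra}
\log|\zeta(s_0)|\le V+1+o(1).
\end{equation}
Put $R=\exp(e^N)$ and $g(s)=\zeta(s)\prod_{p\le R}(1-p^{-s})$. The Dirichlet series of $g-1$ involves only integers larger than $R$. So $f(s)=(1-1/s)R^{s-1/2}(g(s)-1)$ is also analytic and of polynomial growth. On the critical line,
\[
\log|g-1|\le\log2+(X-V)_++(V-S_N)_+ .
\]
Since $R^\delta=e^{a+1}$, we get $|g(s_0)-1|\le(2+o(1))e^{-(a+1)}e^{1+(a-3)}<\frac12$. The logarithm of the modulus of the finite Euler product is bounded and harmonic in the half-plane. Hence
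\[
\log|\zeta(s_0)|=\log|g(s_0)|+\Pi_h[S_N]\ge-\log2+V+3,
\]
which contradicts \eqref{eq:contra}.
\end{proof}

Let $\rho^\circ$ be the restriction of $\rho^-$ to the points $h$ with $\Pi_h[\,|W_h(N)-S_N|\,]\le a-3$. We have $\log(2+\delta\log T)\lesssim\ell$. By Proposition~\ref{prop:comp}(1),(4) and Markov's inequality, the restriction removes a proportion $O(\ell^4/a)\le1/\ell$ of the mean.

At every point counted by $\rho^\circ$ we have $W_h(N)\ge V+a$, so Lemma~\ref{lem:det} applies. With $\varphi=(X-V)_+$,
\[
\Lambda\rho^\circ(J')\le\int_{J'}\Pi_h[\varphi]\,dh\le\int_J\varphi+C_{J,J'}\,\delta\int_\R\frac{\varphi(u)}{1+u^2}\,du .
\]
For $|u|\le T/2$, the mean square of $\zeta$ gives $\E\varphi(u)\le e^{-2V}\E e^{2X(u)}\lesssim e^{n-2V}$. For $|u|>T/2$ we have $\varphi(u)\lesssim\log|u|$. So the last term has mean $O_{\ell,J,J'}(e^{-2V})$, which is $o(\Lambda)$. Finally, $\varphi\le b\1\{X>V\}+\Phi/b$. This proves \eqref{eq:low}. \qed

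\section{Verification of the comparison estimates for the zeta function}\label{sec:zeta}

\subsection{Mean values}
Extend $\theta$ completely multiplicatively. Call a trigonometric polynomial \emph{short} if it has the form $H=\sum c(b,b')\theta_b\overline{\theta_{b'}}$, summed over coprime $b,b'\le T^{1/100}$. If $H\ge0$, then $|c(b,b')|\le\Q[H]$. Let $P(z)=\prod_{p\le T}(1-\theta_pp^{-1/2-z})^{-1}$.

\begin{lemma}\label{lem:mean}
If $H\ge0$ is short and $h\in I$, then $\E[H]=(1+O(T^{-1/2}))\Q[H]$ and
\[
\E[He^{4X(h)}]\lesssim\sup_{|\alpha|\le81/\log T}\Q\big[H|P(ih+\alpha)|^4\big]+T^{-1/10}\Q[H].
\]
\end{lemma}

\begin{proof}
The first claim follows by termwise integration, since $|\log(b/b')|\gtrsim T^{-1/100}$ for $b\ne b'$.

For the second, let $w(t)=w_0(t/T)$, where $w_0\ge0$ is smooth, supported in $[\frac12,4]$, and at least $1$ on $[\frac34,3]$. Translating $t$ and rotating the $\theta_p$ reduces the problem to bounding $T^{-1}\int H|\zeta(\frac12+it)|^4w(t)\,dt$, with $h=0$.

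We use the theorem of Hughes and Young \cite[Theorem 1.1]{HY}. For coprime $b,b'\le T^{1/100}$ and shifts $\alpha_j=O(1/\log T)$, it evaluates
\[
\int\Big(\frac b{b'}\Big)^{-it}\zeta(\tfrac12+\alpha_1+it)\zeta(\tfrac12+\alpha_2+it)\zeta(\tfrac12+\alpha_3-it)\zeta(\tfrac12+\alpha_4-it)w(t)\,dt
\]
as a sum of six terms $\mathcal Z_{b,b'}(\alpha')\int(t/2\pi)^{-\chi}w(t)\,dt$, with error $O_\varepsilon(T^{3/4+\varepsilon}(bb')^{7/8})$. In each term, $\alpha'$ is obtained by exchanging zero, one or two of $\alpha_1,\alpha_2$ with equally many of $\alpha_3,\alpha_4$, and changing the signs of the exchanged shifts. The number $\chi$ is the sum of the exchanged shifts. The function $\mathcal Z_{b,b'}(\alpha)$ is the meromorphic continuation of the diagonal sum $\sum_{bm_1m_2=b'm_3m_4}\prod_jm_j^{-1/2-\alpha_j}$.

Split the Euler product of this sum at $T$. If $\zeta_T$ denotes $\zeta$ without its factors at $p\le T$, then
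\[
\mathcal Z_{b,b'}(\alpha)=\Q\big[\theta_b\overline{\theta_{b'}}\,P(\alpha_1)P(\alpha_2)\overline{P(\bar\alpha_3)P(\bar\alpha_4)}\big]\,
\frac{\prod_{i\le2<j}\zeta_T(1+\alpha_i+\alpha_j)}{\zeta_T(2+\alpha_1+\alpha_2+\alpha_3+\alpha_4)} .
\]
As in \cite{HRS}, take $|\alpha_j|=3^j/\log T$. Then $|\alpha_i\pm\alpha_j|\asymp1/\log T$ for $i\ne j$, so by Mertens' theorem the last fraction is $O(1)$ in all six terms. It does not depend on $b,b'$. Sum against $c(b,b')$ and apply H\"older's inequality with the weight $H$. This gives the stated bound for the shifted integral. That integral is analytic in the shifts, so its value at zero is its average over the four circles.
\end{proof}

\subsection{Approximation of Gaussian kernels by polynomials}
Fix a level $j$ and write $q=q_j$. Let $Y\in\R^d$, with $d\in\{1,2\}$, be the vector of values of $Y_j$ at the centers of $d$ distinct cells of level $j$. Given $\theta$, the corresponding increments $U_j$ have density
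\[
g_j=g_j(\theta,u)=(2\pi)^{-d}\int_{\R^d}e^{i\xi\cdot(Y-u)}e^{-|\xi|^2/(2q^{10})}\,d\xi
\]
at $u$. Let $f_j(u)=\Q[g_j]$, which is a probability density on $\R^d$. For $u\in[-q,q]^d$ we have $f_j(u)\ge e^{-Cq^{12}}$, because $\Q(|Y|\le q)\ge\frac12$.

For such $u$, restrict the integral to $|\xi|\le q^{12}$. Replace $e^{i\xi\cdot(Y-u)}$ by its Taylor polynomial of degree $M-1$, where $M=2\lceil q^{30}\rceil$. This gives a real polynomial $g_j^0$ in $Y$ with
\[
|g_j-g_j^0|\le\varepsilon_j:=e^{-q^{14}/3}+q^{24}\frac{(q^{12}|Y-u|)^M}{M!}.
\]
Since $M$ is even, $\varepsilon_j$ is a polynomial. By Hoeffding's inequality $Y$ is uniformly subgaussian under $\Q$, so $\|\varepsilon_j\|_{L^4(\Q)}\le e^{-q^{13}}$. The polynomial $g_j^+=g_j^0+\varepsilon_j$ satisfies
\begin{equation}\label{eq:gplus}
0\le g_j\le g_j^+\le g_j+2\varepsilon_j .
\end{equation}

For the small primes put $g_r=\1_B$. Choose trigonometric polynomials $g_r^+$ and $\varepsilon_r$, independent of $T$, that satisfy \eqref{eq:gplus}. Take $\Q[\varepsilon_r]$ so small that $\Q[\varepsilon_r]\le\Q(B)/\ell$ and $\Q[g_r^+e^{4S_r(h)}]\lesssim\Q(B)e^{4\sigma(h)}$ on $I$.

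Every product used below has degree $O((n-j)^{30})$ in the primes of $\cP_j$. It is short, because $\sum_{j\le N}(n-j)^{30}e^j\lesssim\ell^{30}e^{-\ell}\log T$. Moreover,
\[
0\le\prod_{j=r}^kg_j^+-\prod_{j=r}^kg_j\le2\sum_{j=r}^k\varepsilon_j\prod_{i\ne j}g_i^+ .
\]
Different levels are independent under $\Q$, so Lemma~\ref{lem:mean} gives
\begin{equation}\label{eq:density}
\E_B\Big[\prod_{j=r+1}^kg_j\Big]=(1+O(1/\ell))\prod_{j=r+1}^kf_j(u_j)\qquad\text{if }|u_j|_\infty\le q_j\text{ for all }j.
\end{equation}
The left side is the joint density of the increments under $\P_B$.

\subsection{Gaussian approximation}
Under $\Q$, the vector $Y$ is a sum of independent terms of size $O(p^{-1/2})$. By Lindeberg's replacement argument, its characteristic function differs from that of the Gaussian vector with the same mean and covariance by $O(|\xi|^3\exp(-e^{j-1}/2))$. After the noise is added, the two densities differ by $O(q^{25}\exp(-e^{j-1}/2))$. Since $q\le j$, this is negligible compared with $e^{-Cq^2}$.

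For bounded $v$, the prime number theorem gives
\[
\sum_{p\in\cP_j}\frac{\cos(v\log p)}p=\int_{e^{j-1}}^{e^j}\frac{\cos(v\xi)}\xi\,d\xi+O(\exp(-ce^{j/2})).
\]
So each increment has variance $\frac12+O(q^{-10})$. If $|h-h'|\ge d_j$, the increments at $h$ and $h'$ have covariance $O(q^{-5})$. Writing $\phi(u)=\pi^{-1/2}e^{-u^2}$, we get for $|u|,|u'|\le q$
\begin{equation}\label{eq:gauss}
f_j(u)=(1+O(q^{-2}))\phi(u),\qquad f_j(u,u')=(1+O(q^{-2}))\phi(u)\phi(u'),
\end{equation}
where the second estimate requires $|h-h'|\ge d_j$.

Let $\widetilde\Q$ be the probability measure proportional to $|P(ih+\alpha)|^4\,\Q$, where $\alpha=O(1/\log T)$. The $\theta_p$ remain independent, with
\[
\widetilde\Q[\theta_p]=2p^{-1/2+ih-\bar\alpha}+O(1/p),\qquad\widetilde\Q[\theta_p^2]=O(1/p).
\]
So $U_j(h)$ has mean $2+O(q^{-5}+e^{j-n})$ and variance $\frac12+O(q^{-10})$. The same argument gives
\begin{equation}\label{eq:tilted}
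\widetilde\Q[g_j^+]=(1+O(q^{-2}))\phi(u-2)=(1+O(q^{-2}))e^{4u-4}\phi(u),\qquad|u|\le q .
\end{equation}
Here we could replace $g_j$ by $g_j^+$ because, on the primes of $\cP_j$, the density $d\widetilde\Q/d\Q$ is bounded in $L^2(\Q)$.

\subsection{Proof of Proposition~\ref{prop:comp}}
Given their increments, the walks and Brownian motion are interpolated in the same way. It therefore suffices to compare densities of increments. Note that $\sum_jq_j^{-2}\lesssim1/\ell$.

\emph{Parts (1) and (5).} Part (1) and the first claim in (5) follow from \eqref{eq:density} and \eqref{eq:gauss}. For the second claim in (5), use the product form in \eqref{eq:gauss} at the levels above $j$. Integrating out the increments and bridges of $h'$ at those levels produces at most the stated supremum. Then integrate out the remaining increments that belong to $h'$ alone. The marginals of the two-dimensional densities $f_i$ are the one-dimensional ones, so what remains is $\lesssim\bE_h[F]$.

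\emph{Part (2).} Apply Lemma~\ref{lem:mean} to $H=\prod_{j=r}^kg_j^+$. The small primes contribute $\lesssim\Q(B)e^{4\sigma(h)}$. The normalizing constant of $\widetilde\Q$ on the other primes is $\asymp e^{4(n-r)}$. With \eqref{eq:tilted}, the main term is
\[
\lesssim\Q(B)\,e^{4(n-k)}\exp\Big(4\sigma(h)+4\sum_ju_j\Big)\prod_j\phi(u_j).
\]
It dominates $T^{-1/10}\Q[H]$, because $\sum_j|u_j|\le n^2$. Since $W_h(k)=\sigma(h)+\sum_ju_j$, this proves (2).

\emph{Part (3).} Bound the indicator by $(U_{k+1}(h)/q)^{2\lceil q\rceil}$ and integrate out the noise. This gives a nonnegative polynomial in the primes of $\cP_{k+1}$ whose $L^2(\Q)$ norm is at most $(C/q)^q$. Include it as one more factor of $H$.

\emph{Part (4).} Write $v$ for the shift, and put
\[
L_j=\Re\sum_{p\in\cP_j}\big(\theta_pp^{-1/2-i(h+v)}+\tfrac12\theta_p^2p^{-1-2i(h+v)}\big).
\]
On $B$ we have
\[
|W_h(N)-S_N(h+v)|\le C+C_r\min(1,|v|)+\sum_{j=r+1}^N|U_j(h)-L_j|.
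\]
By Hoeffding's inequality, $Y_j(h_j)-L_j$ is subgaussian under $\Q$ with scale $O(\eta_j)$, where $\eta_j=q^{-5}+\min(1,e^j|v|)$ and $q=q_j$.

Let $|u|\le q$, and suppose that $|u-L_j|>2q^3\eta_j$. Then one of two things happens. Either $|u-Y_j(h_j)|>q^{-2}$, which forces $g_j\le q^5e^{-q^6/2}$, or $|Y_j(h_j)-L_j|>q^3\eta_j$, which has probability at most $2e^{-cq^6}$. By the Cauchy--Schwarz inequality and \eqref{eq:gplus},
\[
\Q[(u-L_j)^2g_j^+]\lesssim(q^3\eta_j)^2\phi(u).
\]
Insert the factor $(u_j-L_j)^2$ in $H$ and apply Lemma~\ref{lem:mean}. Together with part (1) and the Cauchy--Schwarz inequality, this gives
\[
\E_B[F(W_h)|U_j(h)-L_j|]\lesssim q_j^3\eta_j\,\bE_h[F].
\]
Since $q_j\le n-j$, we have $\sum_jq_j^3\eta_j\lesssim\log^4(2+|v|e^n)$. \qed

\appendix

\section{Brownian bridges and logarithmic barriers}\label{app:ballot}

A Brownian bridge of duration $m$ from $x>0$ to $z>0$ stays positive with probability $1-e^{-4xz/m}$. Conditioned to do so, it is a three-dimensional Bessel bridge. That is, it is the modulus of a Brownian bridge in $\R^3$ from a point of norm $x$ to a random point of norm $z$; see \cite[Chapter XI]{RY}. The next lemma is a form of Bramson's entropic repulsion. We include a proof for the sake of the uniformity that we need.

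\begin{lemma}\label{lem:ballot}
Let $\omega$ be a Brownian bridge of integer duration $m$ from $x\ge2$ to $z\ge2$. Let $A>0$ and $\varrho(t)=\min(x+t,z+m-t)$. If $x,z\le2m$, then for either sign,
\[
\bP(\omega\ge\pm A\log\varrho\text{ on }[0,m])=(1-e^{-4xz/m})\big(1+O_A(\min(x,z)^{-1/4})\big).
\]
For all $x,z\ge2$, this probability is $\lesssim_A\min(1,xz/m)$.
\end{lemma}

\begin{proof}
The last claim is trivial if $x$ or $z$ exceeds $2m$, and otherwise follows from the first. For the first, it suffices to bound the probability that $\omega\ge-A\log\varrho$ everywhere but $\omega<A\log\varrho$ somewhere.

On this event there is an integer $j$ such that, with $b=A\log(\varrho(j)+1)$,
\[
\omega\ge-b\text{ on }[0,m],\qquad\min_{[j,j+1]}\omega\le b .
\]
Indeed, if the minimum of $\omega$ is negative, take the interval where it is attained. Otherwise take any interval where $\omega<A\log\varrho$ occurs. The first condition has probability at most $(1+b)^2(1-e^{-4xz/m})$. We claim that the second has conditional probability $\lesssim_A\varrho^{-3/2}\log^3\varrho$, where $\varrho=\varrho(j)$. We may assume that $\varrho$ is large.

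Suppose that $\min(j,m-j)\ge\varrho/2$. The bridge in $\R^3$ whose modulus is $\omega+b$ has density $O(\varrho^{-3/2})$ at time $j$. Its drift is $O(1+b)$, so it moves by $O_A(\log\varrho)$ during $[j,j+1]$, except with probability $O(\varrho^{-2})$. The claim follows.

Otherwise, the endpoint nearer to $j$ has height at least $\varrho/2$. On $[j,j+1]$ the unconditioned bridge then has mean at least $\varrho/8$ and fluctuations of order at most $\sqrt\varrho$. So it reaches $b$ there with probability $\lesssim e^{-c\varrho}$. By Pitt's inequality \cite{Pitt} for nonnegatively correlated Gaussian variables, conditioning on the increasing event $\{\omega\ge-b\}$ can only lower this probability.

Finally, $\sum_j\varrho(j)^{-3/2}\log^5\varrho(j)\lesssim\min(x,z)^{-1/4}$.
\end{proof}

\section{Multiplicative chaos of the Euler product}\label{app:chaos}

We prove Lemma~\ref{lem:small}. The critical case adapts the usual stopping argument for derivative martingales; compare \cite{DRSV}. Mertens' theorem gives $\Q[e^{2\beta S_r}]\asymp e^{\beta^2r}$, and in particular $\log Z_r=r+O(1)$.

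Let $M_r=e^{2S_r}/Z_r$ and $\xi_r=\log Z_r-S_r$. Let $\Q^h$ be the law under which the $\theta_p$ are independent with densities $(1-1/p)|1-\theta_pp^{-1/2-ih}|^{-2}$. On the primes with $\log p\le e^r$ it has density $M_r(h)$ with respect to $\Q$. By the Poisson formula, $\xi_r(h)$ is a centered random walk under $\Q^h$. Its increments are independent and uniformly subgaussian, with variances tending to $\frac12$. By symmetry $S_r'(h)$ is centered under $\Q^h$, and its variance is $O(e^{2r})$.

\emph{Proof of \eqref{eq:small}.} We use $\max_I|f|\le\int_I(|f|+|f'|)$. With $f=e^{2S_r}$ this gives
\begin{equation}\label{eq:max}
\Q[\max_Ie^{2S_r}]\lesssim e^{2r}.
\end{equation}
By Hoeffding's inequality, $S_r'(h)$ and $S_r''(h)$ have $L^{2r}(\Q)$ norms $O(\sqrt r\,e^r)$ and $O(\sqrt r\,e^{2r})$. Taking $f=(S_r')^{2r}$ shows that $\max_I|S_r'|$ has $L^{2r}(\Q)$ norm $O(\sqrt r\,e^r)$. Markov's inequality gives \eqref{eq:small}.

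\emph{The highest points.} Let $H_r=\{h\in I:S_r(h)>r-2r^{1/5}\}$. For $\beta<1$, on $H_r$ we have $e^{2\beta S_r}\le e^{2S_r-2(1-\beta)(r-2r^{1/5})}$. So $\int_{H_r}e^{2\beta S_r-\beta^2r}$ has mean $O(e^{-c_\beta r})$. For $\beta=1$, its mean on the event \eqref{eq:small} is $\lesssim\Q^h(|\xi_r(h)|\le3r^{1/5})\lesssim r^{1/5-1/2}$, by the Berry--Esseen theorem. In both cases, with probability tending to one,
\begin{equation}\label{eq:high}
r^{1/5}\int_{H_r}e^{2\beta S_r-\beta^2r}\le r^{-1/15}.
\end{equation}

Suppose that \eqref{eq:small} and \eqref{eq:high} hold and that $|\sigma-S_r|\le1$. Then $D'_\beta(I)$, $D_\beta(H_r)$ and $|\mu_{\beta,r}|(H_r)$ are all $O(r^{-1/15})$. On $I\setminus H_r$, the densities of $D_\beta$ and $\mu_{\beta,r}$ are positive and comparable. So \eqref{eq:Dmu} will follow from the convergence of $\mu_{\beta,r}(J)$. We also see that the negative part of $\mu_{1,r}$ on $I$ tends to zero in probability.

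\emph{Convergence.} Let $f$ be bounded and supported in $I$. For $\beta<1$, $\mu_{\beta,r}(f)$ is an $L^1$-bounded martingale, so it converges almost surely.

For $\beta=1$, fix $K>0$ and let $t_h$ be the first $r\ge1$ with $\xi_r(h)<-K-2\log r$. By \eqref{eq:max}, we have $t_h=\infty$ for all $h\in I$, except with $\Q$-probability $O(e^{-2K})$. It therefore suffices to show that the martingale $\int f(h)\,(\xi M)_{r\wedge t_h}(h)\,dh$ is bounded in $L^1(\Q)$. Since $\xi$ is centered under $\Q^h$, this follows if $\sup_r\Q^h[(\xi_{r\wedge t_h})_-]<\infty$.

Let $j\ge2$ and $b=K+2\log j$, and let $E$ be the event that $\xi_i\ge-b$ for all $i\le j$. Optional stopping, with the overshoot bounded by the largest increment, gives $\Q^h[(\xi_j+b)\1_E]\lesssim_K\log j$. Harris' inequality bounds the left side below by $\Q^h[(\xi_j+b)_+]\,\Q^h(E)\gtrsim\sqrt j\,\Q^h(E)$. Hence $\Q^h(t_h>j)\lesssim_Kj^{-1/2}\log j$, and $\log t_h$ is integrable. Writing $\Delta\xi_j$ for the increments, with $\Delta\xi_1=\xi_1$, we have the integrable bound
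\[
(\xi_{r\wedge t_h})_-\le K+3\log t_h+\sum_{j\ge1}(|\Delta\xi_j|-\log j)_+ .
\]
So $\mu_{1,r}(f)$ converges almost surely.

Along a subsequence on which the negative parts vanish almost surely, $\mu_{\beta,r}$ now converges vaguely to a measure $\mu_\beta\ge0$. Its law is translation invariant, so it has no fixed atoms. It follows that $\mu_{\beta,r}(J)\to\mu_\beta(J)$ for each bounded interval $J$.

\emph{Zero--one law.} Off $H_r$ we have $\xi_r\ge r^{1/5}$, so $\int_IM_r\to0$ in probability. Hence, for every $\beta\le1$, omitting finitely many primes from the construction multiplies $\mu_\beta$ by a positive continuous function. Kolmogorov's zero--one law therefore applies to the event $\{\mu_\beta(J)>0\}$. \qed

\begin{thebibliography}{99}
\bibitem{AB} L.-P. Arguin and E. Bailey: Large deviation estimates of Selberg's central limit theorem and applications. Int. Math. Res. Not. (2023).
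\bibitem{ABBRS} L.-P. Arguin, D. Belius, P. Bourgade, M. Radziwi\l\l, and K. Soundararajan: Maximum of the Riemann zeta function on a short interval of the critical line. Comm. Pure Appl. Math. 72 (2019).
\bibitem{ABR1} L.-P. Arguin, P. Bourgade, and M. Radziwi\l\l: The Fyodorov--Hiary--Keating conjecture. I. arXiv:2007.00988.
\bibitem{ABR2} L.-P. Arguin, P. Bourgade, and M. Radziwi\l\l: The Fyodorov--Hiary--Keating conjecture. II. arXiv:2307.00982.
\bibitem{AC} L.-P. Arguin and N. Creighton: Lower bounds for the large deviations and moments of the Riemann zeta function on the critical line. arXiv:2603.01711.
\bibitem{AHK} L.-P. Arguin, L. Hartung, and N. Kistler: High points of a random model of the Riemann-zeta function and Gaussian multiplicative chaos. Stochastic Process. Appl. 151 (2022).
\bibitem{AOR} L.-P. Arguin, F. Ouimet, and M. Radziwi\l\l: Moments of the Riemann zeta function on short intervals of the critical line. Ann. Probab. 49 (2021).
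\bibitem{SCLT} \emph{Asymptotics in Selberg's central limit theorem}. Preprint, arXiv:2612.30998.
\bibitem{Ber} N. Berestycki: An elementary approach to Gaussian multiplicative chaos. Electron. Commun. Probab. 22 (2017).
\bibitem{BL} M. Biskup and O. Louidor: On intermediate level sets of two-dimensional discrete Gaussian free field. Ann. Inst. H. Poincar\'e Probab. Statist. 55 (2019).
\bibitem{Bra} M. Bramson: Maximal displacement of branching Brownian motion. Comm. Pure Appl. Math. 31 (1978).
\bibitem{CHL} A. Cortines, L. Hartung, and O. Louidor: The structure of extreme level sets in branching Brownian motion. Ann. Probab. 47 (2019).
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield, and V. Vargas: Critical Gaussian multiplicative chaos: convergence of the derivative martingale. Ann. Probab. 42 (2014).
\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary, and J. P. Keating: Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. Phys. Rev. Lett. 108 (2012).
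\bibitem{FK} Y. V. Fyodorov and J. P. Keating: Freezing transitions and extreme values: random matrix theory, $\zeta(1/2+it)$, and disordered landscapes. Philos. Trans. R. Soc. A 372 (2014).
\bibitem{Har1} A. J. Harper: Sharp conditional bounds for moments of the Riemann zeta function. arXiv:1305.4618.
\bibitem{Har2} A. J. Harper: On the partition function of the Riemann zeta function, and the Fyodorov--Hiary--Keating conjecture. arXiv:1906.05783.
\bibitem{HRS} W. Heap, M. Radziwi\l\l, and K. Soundararajan: Sharp upper bounds for fractional moments of the Riemann zeta function. Q. J. Math. 70 (2019).
\bibitem{HY} C. P. Hughes and M. P. Young: The twisted fourth moment of the Riemann zeta function. J. Reine Angew. Math. 641 (2010).
\bibitem{JLW} J. Junnila, G. Lambert, and C. Webb: Multiplicative chaos measures from thick points of log-correlated fields. Comm. Pure Appl. Math. 77 (2024).
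\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette, and O. Zeitouni: The mass of the critical C$\beta$E chaos. arXiv:2611.38764.
\bibitem{Naj} J. Najnudel: On the extreme values of the Riemann zeta function on random intervals of the critical line. Probab. Theory Related Fields 172 (2018).
\bibitem{PZ} E. Paquette and O. Zeitouni: The extremal landscape for the C$\beta$E ensemble. arXiv:2209.06743.
\bibitem{Pitt} L. D. Pitt: Positively correlated normal variables are associated. Ann. Probab. 10 (1982).
\bibitem{RY} D. Revuz and M. Yor: Continuous Martingales and Brownian Motion. Third edition, Springer, 1999.
\bibitem{SW} E. Saksman and C. Webb: The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line. Ann. Probab. 48 (2020).
\end{thebibliography}

\end{document}
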